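\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}

\title{Sharpness of the phase transition for monotone Poisson percolation in $\bbR^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider any percolation model on $\bbR^d$, $d\ge2$, which is a monotone and symmetric function of a Poisson process. Assume that it agrees locally with a monotone model of range $t$, up to an error of probability $O(t^{-K})$, where $K$ depends only on $d$. We prove that there exists $p_c\in[0,1]$ such that
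\begin{itemize}
\item for $p<p_c$, connection probabilities decay fast,
\item for $p>p_c$, the model percolates in a slab, large clusters are locally unique, and the radius of finite clusters has a fast decaying tail.
\end{itemize}
Moreover, $p_c$ is continuous under local convergence. The proof uses no BK inequality, no Markov property and no explicit description of the model. It applies, for instance, to the vacant set of the Boolean model with unbounded radii, and to weighted Voronoi and confetti percolation with polynomial tails.
\end{abstract}

\section{Introduction}

\paragraph{Motivation.} A phase transition is sharp when finite clusters are tiny at every parameter other than the critical one. For Bernoulli percolation, this was proved by Menshikov \cite{Men86} and by Aizenman and Barsky \cite{AB87} below $p_c$, and by Grimmett and Marstrand \cite{GM90} above $p_c$. Their proofs rely heavily on independence. Duminil-Copin, Raoufi and Tassion \cite{DRT19} used the OSSS inequality to treat the subcritical phase of Voronoi percolation in all dimensions, and suggested that many continuum models could be handled likewise. Subcritical sharpness has since been obtained for the Boolean model \cite{DRT20,DT22}, for $k$-percolation and confetti percolation \cite{LPY23}, and for models with short-range dependencies \cite{HM26}. The supercritical phase of Voronoi percolation was settled by Dembin and Severo \cite{DS23}.

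These arguments use specific features of the models. For Voronoi percolation, for example, two nearby clusters are joined by hand, at a cost exponential in their distance. One can afford this only because large cells are extremely rare. The purpose of this article is to show that such features are not needed: monotonicity, symmetry and a polynomial rate of approximation imply sharpness on both sides of $p_c$.

\bigbreak
Fix $d\ge2$. We use the $\ell^\infty$ norm $|\cdot|$ and write $B_r(x)=x+[-r,r]^d$ and $B_r=B_r(0)$. Points of $\bbZ^d$ are called \emph{lattice points}. For a lattice point $x$, we call $Q_x=B_1(x)$ a \emph{cube}. Every point of $\bbR^d$ is interior to some cube.

Let $(E^\pm,\nu^\pm)$ be two $\sigma$-finite spaces of marks, one of which may be trivial. Under $\bbP_p$, for $p\in(0,1)$, the pair $\eta=(\eta^+,\eta^-)$ consists of independent Poisson processes on $\bbR^d\times E^\pm$ with intensities $p\,dx\,d\nu^+$ and $(1-p)\,dx\,d\nu^-$. A \emph{monotone model} is a measurable rule assigning to $\eta$ an open set $\omega\subset\bbR^d$, the \emph{black} set, which grows when points are added to $\eta^+$ or removed from $\eta^-$. It has \emph{range} $t$ if the color of each $x$ depends only on the points located in $B_t(x)$ whose marks lie in fixed sets $E_t^\pm$, with $\nu^\pm(E^\pm_t)\le Ct$.

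We consider monotone models $\omega$ for which there are monotone models $\omega^t$ of range $t$, $t=1,2,\dots$, satisfying the following assumptions.
\begin{itemize}
\item[(H1)] The law of $(\omega,\omega^t)$ is invariant under the isometries of $\bbR^d$ that preserve $\bbZ^d$.
\item[(H2)] $\bbP_p[Q_0\subset\omega]>0$ for every $p$.
\item[(H3)] For every compact interval $J\subset(0,1)$,
$$\rho(t):=\sup_{p\in J}\bbP_p[\omega\cap Q_0\ne\omega^t\cap Q_0]\le Ct^{-K}.$$
\end{itemize}
Site percolation models on $\bbZ^d$ are included: take for $\omega$ the interior of the union of the unit boxes centered at open sites.

We write $S\lr S'$ if a black path joins $S$ to $S'$, and we add ``in $\Lambda$'' if the path must stay in $\Lambda$. Set $p_c=\inf\{p:\bbP_p[0\lr\infty]>0\}$, with $\inf\emptyset=1$. Given $p$, fix $J$ containing $p$ in its interior and let $\rho_*(t)=\sup_{s\ge t}s^K\rho(s)$. A sequence is called \emph{small} if, for some $c,C>0$, it is bounded by
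$$C\big(n^{-3d}\rho_*(n^c)+e^{-n^c}\big).$$
A small sequence is always $O(n^{-3d})$. It decays faster than any polynomial, or stretched exponentially, whenever $\rho$ does.

\begin{theorem}\label{thm:main}
There exists $K=K(d)$ such that every monotone model satisfying {\rm(H1)--(H3)} has the following properties.
\begin{enumerate}
\item For $p<p_c$, $\bbP_p[B_n\lr\partial B_{2n}]$ is small. If $\rho(t)\le C\exp(-t^{1+\gamma})$ for some $\gamma>0$, then $\bbP_p[0\lr\partial B_n]$ decays exponentially.
\item For $p>p_c$, the model percolates in $\bbR^2\times[-L,L]^{d-2}$ for some $L$, and the three sequences
$$\bbP_p[B_n\nlr\infty],\qquad \bbP_p[0\lr\partial B_n,\ 0\nlr\infty],$$
$$\sup_{S,S'\subset B_n}\bbP_p[S\lr\partial B_{2n},\ S'\lr\partial B_{2n},\ S\nlr S'\text{ in }B_{2n}]$$
are small.
\end{enumerate}
\end{theorem}

Here are some examples. Below, $\|\cdot\|$ is the Euclidean norm and balls are Euclidean.

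\begin{corollary}\label{cor:ex}
Let the points carry i.i.d.\ radii $r\ge0$ with $\bbE[r^{K+d}]<\infty$. Theorem~\ref{thm:main} applies to the following sets, where $r>0$ in {\rm(a)} and {\rm(c)}.
\begin{itemize}
\item[\rm(a)] The points covered by at least $k$ open balls of $\eta^+$, or by fewer than $k$ closed balls of $\eta^-$. For $k=1$, these are the occupied and vacant sets of the Boolean model.
\item[\rm(b)] The points $x$ for which $\|x-y\|-r$ has a smaller minimum over $(y,r)\in\eta^+$ than over $(y,r)\in\eta^-$. This is weighted Voronoi percolation, and $r=0$ gives Voronoi percolation.
\item[\rm(c)] The points covered by an open ball of $\eta^+$ before any closed ball of $\eta^-$, when balls arrive at times $s>0$ with intensity $ds$. This is confetti percolation.
\end{itemize}
\end{corollary}

\begin{corollary}\label{cor:loc}
Let $\omega$ satisfy {\rm(H1)--(H3)}, and let $\omega_1,\omega_2,\dots$ satisfy {\rm(H1)} and {\rm(H3)} with common constants. If $\bbP_p[\omega_j\cap B_n\ne\omega\cap B_n]\to0$ for all $p$ and $n$, then $p_c(\omega_j)\to p_c(\omega)$. In particular, $p_c(\omega^t)\to p_c(\omega)$.
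\end{corollary}

For Voronoi percolation, Theorem~\ref{thm:main} recovers the exponential decay of \cite{DRT19} and the slab percolation of \cite{DS23}. For the vacant set of the Boolean model, \cite{DRT20} assumes bounded radii; the planar case is treated in \cite{ATT18}. Some rate in (H3) is necessary. The vacant set of the planar ellipses model with tail exponent $2$ is monotone, never percolates, and crosses large boxes with probability bounded below at small intensities \cite{TU17}.

Let us also say what we do not prove. Our value of $K$ is of order $d^5$ and is surely not optimal. For the occupied set of the Boolean model, the moment assumptions of \cite{DRT20,DT22} are much weaker. Assumption (H3) excludes random interlacements and Poisson cylinders. We obtain neither the linear lower bound on the percolation probability of \cite{DRT19}, nor the optimal supercritical rates of \cite{DS23}. We say nothing about $p=p_c$, which was recently settled for Bernoulli percolation; see \cite{KN24,Bla26}.

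\bigbreak
The architecture of the proof comes from the work of Duminil-Copin, Goswami, Rodriguez and Severo on the Gaussian free field \cite{DGRS23}; see also \cite{Sev22,DS23}. One assumes that there is an interval of parameters in which neither connections nor disconnections are very unlikely. In this interval, one compares the model with a finite-range one, in the spirit of Aizenman and Grimmett \cite{AG91}, and reaches a contradiction. The comparison requires a local surgery, and the cost of this surgery determines which models can be treated.

We bring two new arguments. The first one, Lemma~\ref{lem:surgery}, replaces the surgery by a combination of the FKG and Poincar\'e inequalities. It has polynomial cost and never modifies the configuration. The second one, in Section~\ref{sec:uniq}, proves local uniqueness at a fixed parameter without a finite-energy property. It couples Lemma~\ref{lem:surgery} with a martingale bound on influences, of the kind used in \cite{AKN87,OS07}, and iterates over layers as in \cite{CCN87}. We also adapt the merging argument of Benjamini and Tassion \cite{BT17}, and the proofs of \cite{DRT19} and \cite{GM90} for finite-range models.

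Throughout, we fix
$$\kappa=7d^2,\qquad a=\kappa+2d+5,\qquad a'=6a\kappa,\qquad b=4da',\qquad K=6b.$$
Parameters $p$ lie in $J$. Constants $c,C$ may change from line to line. We write $\Delta(n)$ for any function of the form $C(n^{-K/3}\rho_*(n^c)+e^{-n^c})$. In both phases, the passage from one scale to all scales is provided by the following standard lemma.

\begin{lemma}\label{lem:renorm}
For every $C_0$ there are $\delta,\ell_*>0$ with the following property. Let $\ell_0\ge\ell_*$ be an integer. For $\ell=10^k\ell_0$, let $H_\ell$ be an event determined by $\omega\cap B_{3\ell}$, and let $H_\ell(x)$ be its translate by $x\in\bbZ^d$. Assume that $H_{10\ell}$ is covered by at most $C_0$ events $H_\ell(x)\cap H_\ell(y)$ with $|x-y|\ge10\ell$. If $\bbP_p[H_{\ell_0}]\le\delta$, then $\bbP_p[H_\ell]\le\Delta(\ell)$ for all these $\ell$.
\end{lemma}

Section~\ref{sec:prelim} gathers the tools. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from three propositions, which are proved in Sections~\ref{sec:comp}--\ref{sec:finite}. The corollaries are proved in Section~\ref{sec:cor}, and Lemma~\ref{lem:renorm} in Section~\ref{sec:renorm}.

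\section{Preliminaries}\label{sec:prelim}

\subsection{Monotone events and the FKG inequality}

A function of $\eta$ is \emph{increasing} if it does not decrease when points are added to $\eta^+$ or removed from $\eta^-$. Its expectation is then nondecreasing in $p$. The FKG inequality \cite[Chapter 20]{LP17} states that bounded increasing functions are positively correlated. It still holds conditionally on the points outside a given region, since the remaining points form a Poisson process.

Write $\bbP^t_p$ for the law of $\omega^t$. Under $\bbP_p^t$, regions at distance more than $2t$ are independent. For every event $A$ determined by the colors in $B_N$, with $N\ge1$,
\begin{equation}\label{eq:transfer}
|\bbP_p[A]-\bbP^t_p[A]|\le CN^d\rho(t).
\end{equation}
In particular, $\bbP^t_p[Q_0\subset\omega]\ge c$ for $t$ large.

\subsection{Russo's formula and the Poincar\'e inequality}

Let $f$ be increasing and $\{0,1\}$-valued, and assume that it depends only on the points in a set of finite intensity. For $\Lambda\subset\bbR^d$, define the \emph{influence}
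$$I_f(\Lambda)=\sum_\pm\int_{\Lambda\times E^\pm}\bbE_p\big|f(\eta+\delta_{(x,m)})-f(\eta)\big|\,dx\,d\nu^\pm(m),$$
where the point is added to $\eta^\pm$. Let $\alpha=\bbE_p[f\mid\eta\text{ outside }\Lambda]$. Russo's formula and the Poincar\'e inequality \cite[Chapters 18 and 19]{LP17} give
\begin{equation}\label{eq:russo}
\frac{d}{dp}\bbE_p[f]=I_f(\bbR^d),\qquad \bbE_p[\min(\alpha,1-\alpha)]\le2\bbE_p[\alpha(1-\alpha)]\le 2I_f(\Lambda).
\end{equation}

We call $z+[0,1)^d$ the \emph{cell} of $z\in\bbZ^d$, and write $I_f(z)$ for its influence. Let $N_z^\pm$ be the number of points of $\eta^\pm$ in this cell with marks in $E_t^\pm$. Let $\zeta_z$ be the variable $N_z^+/p-N^-_z/(1-p)$ minus its mean. If $f$ is a function of $\omega^t$, then the Mecke formula and the Poisson moment generating function give, for $0\le\lambda\le1$,
\begin{equation}\label{eq:score}
I_f(z)=\bbE_p[\zeta_zf],\qquad \bbE_p[\zeta_z^2]\le Ct,\qquad \bbE_p[e^{-\lambda\zeta_z}]\le e^{Ct\lambda^2}.
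\end{equation}

\subsection{The OSSS inequality}

Consider an algorithm that determines $f$ by revealing cells one at a time, and let $\delta_z$ be the probability that it reveals the cell of $z$. The OSSS inequality \cite{OSSS}, in the form given in \cite[Section 2.3]{DRT19}, bounds $\mathrm{Var}(f)$ by the sum over $z$ of $\delta_z$ times the probability that resampling the cell of $z$ changes $f$. By \eqref{eq:russo}, this probability is at most $2I_f(z)$. Hence
\begin{equation}\label{eq:osss}
\mathrm{Var}(f)\le2\max_z\delta_z\cdot\frac{d}{dp}\bbE_p[f].
\end{equation}

We will \emph{explore the cluster} of a set $S$ in a box as follows. As long as an unexamined cube meets $S$, or meets the part of the cluster found so far, we examine it by revealing the cells within distance $t+2$ of its center. This determines all the points connected to $S$ by $\omega^t$ in the box.

\subsection{Links}

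A \emph{link} is a pair $e=(x,y)$ of lattice points, possibly with $x=y$. Its length is $|x-y|$. The configuration $\omega+e$ is obtained by coloring $Q_x$ and $Q_y$ black and allowing paths to jump from one to the other. For $R\ge\max(1,|x-y|)$, let
$$\mathcal J_R(e)=\{Q_x\cup Q_y\subset\omega\text{ and }Q_x\lr Q_y\text{ in }B_{3R}(x)\}.$$
On this event, adding $e$ does not change the connections in any domain containing $B_{3R}(x)$. The next lemma is a well-known reflection argument; see \cite{Cer15}.

\begin{lemma}\label{lem:twopoint}
Let $\bbP$ be $\bbP_p$, or $\bbP_p^t$ with $t$ large. If $R$ is a large integer and $\bbP[Q_0\lr\partial B_R]\ge R^{-2d}$, then $\bbP[\mathcal J_R(e)]\ge R^{-\kappa}$ for every link $e$ of length at most $R$.
\end{lemma}

\begin{proof}
Let $1\le n\le R$. There is a lattice point $w\in\partial B_n$ with $\bbP[Q_0\lr Q_w\text{ in }B_n]\ge q:=R^{-2d}(3R)^{-d}$. By symmetry, we may assume that $w_1=n$. Reflect this event in the hyperplane $\{x_1=n\}$ and require $Q_w$ to be black. By FKG, $Q_0$ is connected to $Q_{2ne_1}$ within distance $n+1$ of the segment $[0,2ne_1]$ with probability at least $cq^2$.

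Use this once in each coordinate direction, and require the cubes at the junctions to be black. Cubes whose centers are at distance $1$ overlap, so parity is not an issue. FKG gives $\bbP[\mathcal J_R(e)]\ge cq^{2d}\ge R^{-7d^2}$.
\end{proof}

\subsection{Surgery through the Poincar\'e inequality}

\begin{lemma}\label{lem:surgery}
Let $g\le g'$ be increasing $\{0,1\}$-valued functions, each depending on a set of finite intensity. Assume that $g=g'$ on an event $H$ which is determined by the points in $\Lambda$ and has probability at least $\tau$. Then
$$\bbE_p[g'-g]\le\tfrac2\tau I_g(\Lambda)\ \text{ if $H$ is increasing},\qquad \bbE_p[g'-g]\le\tfrac2\tau I_{g'}(\Lambda)\ \text{ if $H$ is decreasing}.$$
\end{lemma}

\begin{proof}
Let $\alpha$ and $\alpha'$ be the conditional expectations of $g$ and $g'$ given the points outside $\Lambda$. If $H$ is increasing, FKG gives $\alpha\ge\tau\alpha'$. Therefore
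$$\alpha'-\alpha\le\min(\alpha',1-\alpha)\le\tfrac1\tau\min(\alpha,1-\alpha),$$
and we conclude by \eqref{eq:russo}. If $H$ is decreasing, FKG gives $1-\alpha'\ge\tau(1-\alpha)$, so that $\alpha'-\alpha\le\frac1\tau\min(\alpha',1-\alpha')$.
\end{proof}

We use this lemma in two ways. To add a link $e$, we take $H=\mathcal J_R(e)$. To delete a box $B_s(x)$, for the event $\{B_r\lr\partial B_N\}$, we take $H=\{B_s(x)\nlr\partial B_L(x)\}$ with $2L<N-r$. On this event no black path from $B_r$ to $\partial B_N$ meets $B_s(x)$, so the deletion has no effect.

\begin{lemma}\label{lem:sprinkle}
Let $\eps>0$ and $u\le1/2$.
\begin{itemize}
\item[\rm(a)] Let $\xi$ contain each link of a finite family independently with probability $u$. Assume that these links have length at most $R$ and satisfy $\bbP^t_p[\mathcal J_R(e)]\ge\tau$. Let $f$ be the indicator of an increasing event in a bounded domain, which is unaffected by adding $e$ when $\mathcal J_R(e)$ occurs. If $u\le c\eps\tau(R+t)^{-2d}$, then $\bbE^t_p[f(\omega+\xi)]\le\bbE^t_{p+\eps}[f(\omega)]$.
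\item[\rm(b)] Let $\omega^-$ be obtained by deleting the interior of each cube independently with probability $u$. Assume that $\bbP^t_{p+\eps}[Q_0\nlr\partial B_L]\ge q$ and $2L<N-r$. If $u\le c\eps q(L+t)^{-d}$, then $\bbP^t_p[B_r\lr\partial B_N]\le\bbP^t_{p+\eps}[B_r\lr\partial B_N\text{ in }\omega^-]$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), set $G(p,u)=\bbE^t_p[f(\omega+\xi)]$. We have
$$\partial_uG=\frac1{1-u}\sum_e\bbE^t_p[f(\omega+\xi+e)-f(\omega+\xi)].$$
Condition on $\xi$ and apply Lemma~\ref{lem:surgery} with $\Lambda=B_{3R+t}(x)$ to each $e=(x,y)$. A point of $\bbR^d$ lies in at most $C(R+t)^{2d}$ of these boxes. By \eqref{eq:russo}, $\partial_uG\le C\tau^{-1}(R+t)^{2d}\partial_pG$, and this remains true at larger $p$ and smaller $u$. Hence $G$ is nondecreasing along the segment from $(p,u)$ to $(p+\eps,0)$.

For (b), the same computation with the decreasing events $\{Q_x\nlr\partial B_L(x)\}$ gives $-\partial_uG\le Cq^{-1}(L+t)^d\partial_pG$. We then follow the segment from $(p,0)$ to $(p+\eps,u)$.
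\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The following condition will serve as a finite-size criterion for the supercritical phase:
$$\mathrm{Crit}(t,p):\qquad \bbP_p[B_t\nlr\partial B_{6t^a}]\le t^{-b}.$$
We need three propositions, whose proofs are postponed. The first one compares $\omega$ with a model of fixed range when the criterion fails.

\begin{proposition}\label{prop:comp}
Let $p_1<p_2$ and $\eps>0$. Assume that $\liminf_n\bbP_{p_1}[B_n\lr\partial B_{2n}]>0$ and that $\mathrm{Crit}(t,p_2)$ fails for all large $t$. Then the following holds for every large enough $t_1$. If $p_1\le p\le p_2-\eps$ and $A=\{B_r\lr\partial B_N\}$, with $N$ large and $r\le N/2$, then
$$\bbP_p[A]\le\bbP^{t_1}_{p+\eps}[A]+CN^{d-K/a},\qquad \bbP^{t_1}_p[A]\le\bbP_{p+\eps}[A]+CN^{d-K/a}.$$
\end{proposition}

The second one draws the consequences of the criterion.

\begin{proposition}\label{prop:crit}
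Let $n$ be a large integer and $t=\lfloor n^{1/a'}\rfloor$. Assume that $\beta:=\bbP_p[B_t\nlr\partial B_{6t^a}]\le t^{-b}$, and set $p'=p+1/t$. Then, for all $S,S'\subset B_n$,
\begin{align}
\bbP_{p'}[\bbZ^d\cap B_{\sqrt n}\nlr\partial B_{3n}]&\le Cn^{3d}(\beta+\rho(t))+Ce^{-n^c},\label{eq:exist}\\
\bbP_{p'}[S\lr\partial B_{2n},\ S'\lr\partial B_{2n},\ S\nlr S'\text{ in }B_{2n}]&\le Cn^d\rho(t)+Ce^{-n^c}.\label{eq:unique}
\end{align}
\end{proposition}

The third one is sharpness at a fixed range. Its constants depend on $t$.

\begin{proposition}\label{prop:finite}
Fix $t$ large and $p<p'$. Assume that $\liminf_n\bbP^t_p[B_n\lr\partial B_{2n}]>0$ and that $\bbP^t_{p'}[Q_0\nlr\partial B_L]>0$ for some $L$. Then $\bbP^t_{p'}[B_r\nlr\partial B_N]\le Ce^{-cr}$ for all $r\le N$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\hat p$ be the supremum of the $p$ such that $\liminf_n\bbP_p[B_n\lr\partial B_{2n}]=0$, with $\sup\emptyset=0$. We prove the first item for $p<\hat p$ and the second one for $p>\hat p$. This implies $\hat p=p_c$.

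\paragraph{Step 1: the case $p<\hat p$.} The events $H_\ell=\{B_\ell\lr\partial B_{2\ell}\}$ satisfy the covering assumption of Lemma~\ref{lem:renorm}, with $x,y\in\ell\bbZ^d$ on $\partial B_{10\ell}$ and $\partial B_{20\ell}$ respectively. We can choose $\ell_0\ge\ell_*$ with $\bbP_p[H_{\ell_0}]\le\delta$. For large $n$, the event $\{B_n\lr\partial B_{2n}\}$ is covered by $C$ translates of $H_\ell$, for a scale $\ell\in(n/100,n/10]$. Its probability is thus at most $\Delta(n)$, which is small.

Assume now that $\rho(t)\le C\exp(-t^{1+\gamma})$, and let $\theta_n=\bbP_p[Q_0\lr\partial B_n]$. Define $t_k=\lceil n_k^{1/(1+\gamma/2)}\rceil$ and $n_{k+1}=2n_k+3t_k$. A path from $Q_0$ to $\partial B_{n_{k+1}}$ has an arm of length $n_k$ at each end. These two arms lie in boxes at distance $3t_k$, so \eqref{eq:transfer} gives
$$\theta_{n_{k+1}}\le Cn_k^d\big(\theta_{n_k}^2+n_k^d\rho(t_k)\big).$$
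For $C'$ and $n_0$ large, $x_k=C'n_k^d\theta_{n_k}$ satisfies $x_0\le1/4$ and $x_{k+1}\le x_k^2+e^{-n_k}$. By induction, $x_k\le2^{-2^k-1}$. Since $n_k\le C2^k$, the decay is exponential.

\paragraph{Step 2: if $p_2>\hat p$, then $\mathrm{Crit}(t,p_2)$ holds for arbitrarily large $t$.} Assume the contrary. Fix $p_1\in(\hat p,p_2)$, set $\eps=(p_2-p_1)/3$, and take $t_1$ large. By Proposition~\ref{prop:comp},
$$\liminf_n\bbP^{t_1}_{p_1+\eps}[B_n\lr\partial B_{2n}]>0.$$
The failure of $\mathrm{Crit}(t_1,p_2)$ and \eqref{eq:transfer} show that $\bbP^{t_1}_{p_2}[Q_0\nlr\partial B_L]>0$ for $L=6t_1^a$. So Proposition~\ref{prop:finite} applies with $p=p_1+\eps$ and $p'=p_1+2\eps$. Using Proposition~\ref{prop:comp} again, we find
$$\bbP_{p_2}[B_r\nlr\partial B_{6r^a}]\le Ce^{-cr}+Cr^{ad-K}\le r^{-b}$$
for all large $r$. This is a contradiction.

\paragraph{Step 3: the criterion implies percolation in a slab.} Let $U_n$ be the event that
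\begin{itemize}
\item some lattice point of $B_{\sqrt n}$ is connected to $\partial B_{3n}$, and
\item any two lattice points of $B_n$ which are connected to $\partial B_{2n}$ are connected to each other in $B_{2n}$.
\end{itemize}
In the setting of Proposition~\ref{prop:crit}, a union bound gives
\begin{equation}\label{eq:Un}
\bbP_{p'}[U_n^c]\le Cn^{3d}(\beta+\rho(t))+Ce^{-n^c}.
\end{equation}
Assume $\mathrm{Crit}(t,p)$ for a large $t$. Take $n=t^{a'}$, so that the right-hand side of \eqref{eq:Un} is $O(n^{-d})$. Let $m=\lfloor n/2\rfloor$, and call a vertex $v$ of the planar lattice $m\bbZ^2\times\{0\}^{d-2}$ \emph{good} if the translate of $U_n$ by $v$ occurs. For a good vertex $v$, let $y_v$ be a lattice point given by the first condition. If $v$ and $v'$ are good neighbors, then $y_v$ and $y_{v'}$ lie in $B_n(v')$ and are connected to $\partial B_{2n}(v')$. They are therefore connected in $B_{2n}(v')$.

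Let $H_\ell$ be the event that a $*$-connected path of bad vertices joins $B_\ell$ to $\partial B_{2\ell}$. Lemma~\ref{lem:renorm} applies with $\ell_0=10m$, because $\bbP_{p'}[H_{\ell_0}]\le C\bbP_{p'}[U_n^c]$. If no infinite path of good vertices starts in $B_N$, then a $*$-circuit of bad vertices surrounds $B_N$. For $N$ large, such a circuit forces one of $C$ translates of $H_\ell$ to occur, for some scale $\ell\ge N/100$. Summing over scales, we find that the model percolates in $\bbR^2\times[-2n,2n]^{d-2}$ at $p'$, and that $\bbP_{p'}[B_N\nlr\infty]\le\Delta(N)$.

\paragraph{Step 4: the case $p>\hat p$.} By Steps 2 and 3, there is $p_3<p$ at which the model percolates in a slab and $\bbP_{p_3}[B_N\nlr\infty]\le\Delta(N)$. The same holds at $p$ by monotonicity. For every large $n$, we may now apply Proposition~\ref{prop:crit} at the parameter $p-1/t\ge p_3$, with $\beta\le\Delta(t)\le t^{-b}$. Since $K/3=8da'$, the bounds \eqref{eq:unique} and \eqref{eq:Un} are small.

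Finally, let $n_0=\lfloor n/2\rfloor$ and $n_{k+1}=\lfloor3n_k/2\rfloor$. On $U_{n_k}$, the event $0\lr\partial B_{2n_k}$ implies $0\lr\partial B_{3n_k}$, and hence $0\lr\partial B_{2n_{k+1}}$. Therefore
$$\bbP_p[0\lr\partial B_n,\ 0\nlr\infty]\le\sum_k\bbP_p[U_{n_k}^c],$$
which is small.
\end{proof}

\section{Proof of Proposition~\ref{prop:comp}}\label{sec:comp}

Let $f=\mathbf 1_A$. Take $t$ large, set $L=6(5t)^a$, and assume that $2L<N-r$. We claim that, for $p_1\le p\le p_2-1/t$,
\begin{equation}\label{eq:dyadic}
\bbP^t_p[A]\le\bbP^{2t}_{p+1/t}[A]\qquad\text{and}\qquad\bbP^{2t}_p[A]\le\bbP^t_{p+1/t}[A].
\end{equation}
The proposition follows from this claim. Indeed, choose $t_1\ge2/\eps$ and apply \eqref{eq:dyadic} to $t=t_1,2t_1,4t_1,\dots$ as long as $2L<N/2$. We reach a range $t\ge cN^{1/a}$, at which \eqref{eq:transfer} has error at most $CN^{d-K/a}$.

To prove \eqref{eq:dyadic}, we interpolate between the two models. For $\sigma\in\{0,1\}^{\bbZ^d}$, define
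$$\chi(x)=\sum_{z\in\bbZ^d}\sigma_z\prod_{i=1}^d(1-|x_i-z_i|)_+,\qquad \omega^\sigma=\big\{(1-\chi)\mathbf 1_{\omega^t}+\chi\mathbf 1_{\omega^{2t}}>\tfrac12\big\}.$$
For fixed $\sigma$, this is a monotone model of range $2t$. It agrees with $\omega$ wherever both $\omega^t$ and $\omega^{2t}$ do. Hence it satisfies \eqref{eq:transfer} with an error $CN^dt^{-K}$.

The assumption at $p_1$ gives $\bbP_{p_1}[Q_0\lr\partial B_R]\ge cR^{-d}$ for large $R$, so Lemma~\ref{lem:twopoint} applies to $\omega$. Together with the failure of $\mathrm{Crit}(5t,p_2)$, this shows that for all $\sigma$ and all $p\in[p_1,p_2]$, the model $\omega^\sigma$ satisfies
\begin{equation}\label{eq:cheap}
\bbP_p[\mathcal J_{10t}(e)]\ge ct^{-\kappa},\qquad\bbP_p[B_{5t}(z)\nlr\partial B_L(z)]\ge ct^{-b},
\end{equation}
for all links $e$ of length at most $10t$ and all $z\in\bbZ^d$.

Let $\mathsf{Piv}_z$ be the event that $f(\omega^\sigma\cup B_{5t}(z))=1$ and $f(\omega^\sigma\setminus B_{5t}(z))=0$. On this event, there are two possibilities.
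\begin{itemize}
\item If $f(\omega^\sigma)=0$, then adding some link with both endpoints in $B_{5t}(z)$ makes $A$ occur. To find it, consider the first and last visits to $B_{5t}(z)$ of a path in $\omega^\sigma\cup B_{5t}(z)$.
\item If $f(\omega^\sigma)=1$, then deleting $B_{5t}(z)$ destroys $A$.
\end{itemize}
By Lemma~\ref{lem:surgery} and \eqref{eq:cheap},
$$\bbP_p[\mathsf{Piv}_z]\le C(t^{2d+\kappa}+t^b)\,I_{f(\omega^\sigma)}(B_{L+2t}(z)).$$
Summing over $z$, we obtain
\begin{equation}\label{eq:piv}
\sum_z\bbP_p[\mathsf{Piv}_z]\le Ct^{b+ad}\frac d{dp}\bbE_p[f(\omega^\sigma)].
\end{equation}

Now let the $\sigma_z$ be independent Bernoulli variables of parameter $s$, and set $G(s,p)=\bbE_p[f(\omega^\sigma)]$. Switching $\sigma_z$ can change $f$ only if $\mathsf{Piv}_z$ occurs and $\omega^t\cap Q_z\ne\omega^{2t}\cap Q_z$. The latter event has probability at most $Ct^{-K}$ and depends on the points in $B_{2t+1}(z)$. It is therefore independent of $\mathsf{Piv}_z$. By \eqref{eq:piv},
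$$|\partial_sG|\le Ct^{b+ad-K}\,\partial_pG\le\tfrac1t\,\partial_pG.$$
Thus $G(s,p+s/t)$ and $G(1-s,p+s/t)$ are nondecreasing in $s\in[0,1]$. This proves \eqref{eq:dyadic}.\qed

\section{Proof of Proposition~\ref{prop:crit}}\label{sec:crit}

By \eqref{eq:transfer}, it suffices to prove both bounds for $\omega^t$. In this section, all configurations are those of $\omega^t$. Set $M=t^a$ and
$$\beta'=\bbP^t_p[B_t\nlr\partial B_{6M}]\le\beta+CM^d\rho(t).$$
Since $\beta'\le1/2$, we have $\bbP^t_p[Q_0\lr\partial B_{6M}]\ge ct^{-d}$. Hence Lemma~\ref{lem:twopoint} applies with $R=3t$ and with $R=2M$, at both $p$ and $p'$.

\subsection{A cluster that goes everywhere}

Let $\cZ\subset\bbZ^d$ be finite and connected. Let $\cU(\cZ)$ be the event that one component of $\omega\cap(\cZ+B_{9M})$ contains a lattice point of $B_M(z)$ for every $z\in\cZ$.

\begin{lemma}\label{lem:ubiq}
We have $\bbP^t_{p'}[\cU(\cZ)^c]\le|\cZ|\,(CM^d\beta'+e^{-t})$.
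\end{lemma}

Taking $\cZ=\bbZ^d\cap B_{4n}$ gives \eqref{eq:exist}, since $M\le\sqrt n$.

\begin{proof}
Let $\xi$ contain each link of length at most $3t$ starting in $\cZ+B_{3M}$ independently with probability $u=t^{-\kappa-2d-2}$. Note that $uM=t^3$. By Lemma~\ref{lem:sprinkle}(a) with $\eps=1/t$, it suffices to prove the bound for $\omega+\xi$ at parameter $p$.

For each lattice point $x$, choose a black path $\pi_x\subset B_{6M}(x)$ from $B_t(x)$ to $\partial B_{6M}(x)$, if there is one. Fix $z\in\cZ$. With probability at least $1-CM^d\beta'$, all the paths $\pi_x$ with $x\in B_{2M}(z)$ exist. Condition on such an $\omega$. We will show that, with probability at least $1-e^{-t}$, the paths $\pi_x$ with $x\in B_M(z)$ are all connected in $(\omega+\xi)\cap B_{9M}(z)$, and $\pi_z$ is connected there to a lattice point of $B_M(z)$. The lemma follows by a union bound over $z$, because $\cZ$ is connected.

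Let $k=\lceil d\log_2(5M)\rceil$. The set $\xi$ dominates the union of $k+1$ independent layers of density $u/(k+1)$. For $0\le j\le k$, set $M_j=2M-j\lfloor M/k\rfloor\ge M$. Let $\cP_j$ be the partition of the paths $\pi_x$, $x\in B_{M_j}(z)$, according to their connections in $B_{9M}(z)$ when the first $j$ layers are added. Let $\cP'_j$ be the set of classes of $\cP_j$ that contain a path $\pi_x$ with $x\in B_{M_{j+1}}(z)$.

Suppose that $\cP_j'$ has two distinct classes $P$ and $P'$. Both meet $\partial B_s(z)$ for every integer $s\in[M_{j+1}+t,M_j]$. Walk through the lattice points of this sphere, from a cube meeting $P$ to a cube meeting $P'$. Each lattice point $x$ on the way is within distance $t$ of its own path $\pi_x$, which belongs to a class of $\cP_j$. At the first change of class, we find a link of length at most $2t+1$ which would join $P$ to another class of $\cP_j$. Its endpoints are within distance $t$ of the sphere. Radii spaced by $3t$ thus give at least $M/(4kt)$ distinct such links. The probability that layer $j+1$ contains none of them is at most
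$$\exp\Big(-\frac{uM}{4k(k+1)t}\Big)\le e^{-2t}.$$

Consequently, outside an event of probability $CkM^de^{-2t}$, the following holds for all $j<k$: either $|\cP'_j|=1$, or layer $j+1$ joins every class of $\cP'_j$ to another class of $\cP_j$. In both cases, $|\cP_{j+1}|\le\max(1,|\cP_j|/2)$. Hence $|\cP_k|=1$.

Finally, $\pi_z$ meets at least $M/2$ cubes $Q_x$ with $x\in B_M(z)$. With probability at least $1-e^{-2t}$, the last layer contains one of the corresponding links $(x,x)$.
\end{proof}

\subsection{Local uniqueness}\label{sec:uniq}

We now prove \eqref{eq:unique}, working at parameter $p'$. Set $w=\lfloor\sqrt n\rfloor\ge M^{3\kappa}$ and $r_j=n+jw$. The events
$$E_j=\{S\lr\partial B_{r_j},\ S'\lr\partial B_{r_j},\ S\nlr S'\text{ in }B_{r_j}\}$$
are nested. It suffices to show that $\bbP^t_{p'}[E_{j+1}]\le\frac12\bbP^t_{p'}[E_j]$ whenever $r_{j+1}\le2n$.

Write $r=r_j$. Condition on the cells $z$ with $|z|\le r+t+1$, which determine $E_j$, and call the other cells \emph{fresh}. Until the end of the section, $\bbP$, $\bbE$ and influences refer to this conditional law. We must show that $\bbP[E_{j+1}]\le1/2$. Let
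$$\cZ=\{x\in\bbZ^d:\ r+\tfrac w{10}\le|x|\le r+\tfrac{9w}{10}\}.$$
All the cells meeting $\cZ+B_{10M}$ are fresh. Hence Lemma~\ref{lem:ubiq} and the bound $\beta\le t^{-b}$ give $\bbP[\cU(\cZ)^c]\le n^{-d}$.

Let $\mathcal C_S$ be the set of points connected to $S$ in $B_{r+w}$. Let $F=F_S$ be the indicator that $\mathcal C_S$ contains a lattice point of $B_M(z)$ for every $z\in\cZ$. This is an increasing function. We prove the two bounds
\begin{align}
\bbP[S\lr\partial B_{r+w},\ F_S=0]&\le\tfrac18,\label{eq:A}\\
\bbP[F_S=F_{S'}=1,\ S\nlr S'\text{ in }B_{r+w}]&\le\tfrac18.\label{eq:B}
\end{align}
Together with \eqref{eq:A} for $S'$, they give $\bbP[E_{j+1}]\le3/8$.

\paragraph{Proof of \eqref{eq:A}.} Let $W(x)=\exp(-D(x)/M)$, where $D(x)$ is the distance from $x$ to the annulus $\{r+w/3\le|\cdot|\le r+2w/3\}$. This weight changes by a bounded factor over distances $O(M)$. It is at most $e^{-w/(5M)}$ at lattice points outside $\cZ$. Define
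$$Y=\sum_{x\in\bbZ^d}W(x)\,\mathbf 1\{Q_x\text{ meets }\mathcal C_S\cup S\},\qquad \Sigma=\sum_{z\text{ fresh}}W(z)I_F(z).$$
We have $Y\le Cn^d$, and the points outside $\cZ$ contribute at most $1$ to $Y$.

Suppose that $F=0$ and that $\cU(\cZ)$ occurs. If $x\in\cZ$ and $Q_x$ meets $\mathcal C_S$, then adding some link $(x,y)$ of length at most $M$ makes $F=1$. By Lemma~\ref{lem:surgery} with $H=\mathcal J_{2M}(x,y)$, each given link has this effect with probability at most $CM^\kappa I_F(B_{7M}(x))$. Summing over $x$ and $y$,
\begin{equation}\label{eq:lower}
\bbE[Y(1-F)]\le C+CM^{\kappa+2d}\,\Sigma.
\end{equation}

We now bound $\Sigma$ from above. Explore $\mathcal C_S$, and let $\mathcal R$ be the set of fresh cells revealed. Put
$$Z=\sum_{z\in\mathcal R}W(z)\zeta_z,\qquad V=\sum_{z\in\mathcal R}W(z)\le Ct^dY.$$
The exploration determines $F$, and the unrevealed $\zeta_z$ remain centered given the exploration. Moreover, $Z$ is the final value of a centered martingale. By \eqref{eq:score},
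$$\Sigma=\bbE[FZ]=\bbE[-Z(1-F)].$$
For $0<\lambda\le1$, the last bound in \eqref{eq:score} and $W\le1$ show that $X=\exp(-\lambda Z-Ct\lambda^2V)$ is the final value of a supermartingale started at $1$. Since $-Z\le Ct\lambda V+X/\lambda$, we obtain
\begin{equation}\label{eq:upper}
\Sigma\le Ct^{d+1}\lambda\,\bbE[Y(1-F)]+1/\lambda.
\end{equation}
Take $\lambda=M^{-\kappa-4d}$. Then \eqref{eq:lower} and \eqref{eq:upper} give $\bbE[Y(1-F)]\le CM^{2\kappa+6d}$. If $S\lr\partial B_{r+w}$, then $Y\ge w/4$. As $w\ge M^{3\kappa}$ and $6d<\kappa$, Markov's inequality proves \eqref{eq:A}.

\paragraph{Proof of \eqref{eq:B}.} Let $F'$ be the indicator of $\{S\lr S'\text{ in }B_{r+w}\}$, and let $q$ be the probability in \eqref{eq:B}. On that event, for every $x\in\cZ$, adding some link with both endpoints in $B_M(x)$ makes $F'=1$. By Lemma~\ref{lem:surgery},
$$|\cZ|\,q\le CM^{\kappa+3d}\sum_zI_{F'}(z),$$
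where the sum runs over the cells meeting $\cZ+B_{8M}$. There are at most $C|\cZ|$ such cells. By \eqref{eq:score} and the Cauchy--Schwarz inequality,
$$\sum_zI_{F'}(z)=\bbE\Big[F'\sum_z\zeta_z\Big]\le C(t|\cZ|)^{1/2}.$$
Since $|\cZ|\ge w\ge M^{3\kappa}$, we get $q\le CM^{3d+1-\kappa/2}\le1/8$.\qed

\section{Proof of Proposition~\ref{prop:finite}}\label{sec:finite}

In this section $t$ is fixed, all configurations are those of $\omega^t$, and constants depend on $t$, $p$ and $p'$. Set $\eps=(p'-p)/3$.

\subsection{Existence of an unbounded cluster}

We follow \cite{DRT19}. For $s\in[p,p']$, let $\theta_n(s)=\bbP^t_s[Q_0\lr\partial B_n]$ if $n\ge2$, and let $\theta_0=\theta_1=1$. For $1\le k\le n$, exploring the cluster of $\partial B_k$ in $B_n$ determines whether $Q_0\lr\partial B_n$. A cube $Q_y$ is examined with probability at most $\theta_{||y|-k|}$. Choose $k$ uniformly at random and average the OSSS inequality over $k$. Then \eqref{eq:osss} gives
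$$\theta_n(1-\theta_n)\le\frac Cn\Big(\sum_{j<n}\theta_j\Big)\theta_n'.$$
For $n\ge L$, we have $1-\theta_n\ge c$ on $[p,p']$. Hence a constant multiple $f_n$ of $\theta_{n+L}$ satisfies $f_n'\ge nf_n/\sum_{j<n}f_j$.

By \cite[Lemma 3]{DRT19}, a bounded convergent sequence of increasing differentiable functions satisfying these inequalities has a threshold: $f_n$ decays exponentially below it, and $\lim f_n>0$ above it. By assumption, $\theta_n(p)\ge cn^{-d}$ for large $n$. The threshold is therefore $p$, and the model percolates at $p+\eps$.

\subsection{Dynamic renormalization}

We follow \cite{GM90}, with independently blackened cubes playing the role of seeds. From now on, $\omega$ has law $\bbP^t_{p+2\eps}$. By Lemma~\ref{lem:sprinkle}, there is $u>0$ with two properties.
\begin{itemize}
\item The set $\omega^-$, in which each open cube is deleted with probability $u$, percolates.
\item If each cube is blackened with probability $u$ in $\omega$, then the probability of $\{B_r\lr\partial B_N\}$ is at most its probability under $\bbP^t_{p'}$.
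\end{itemize}
A \emph{layer} blackens each cube independently with probability $u/(4d\,7^d)$. A \emph{face} of $B_n$ is a set of lattice points with one coordinate equal to $n$ or $-n$, and with each other coordinate in a prescribed one of $[0,n]$ and $[-n,0]$. There are $D=d2^d$ faces. For $\mathcal K\subset\bbR^d$, let $\hat{\mathcal K}$ be the union of the cubes meeting $\mathcal K$, and let $\mathcal K^+=\hat{\mathcal K}+B_{2t+1}$.

\begin{lemma}\label{lem:step}
For every $\delta>0$ there are integers $m$ and $n\ge m+2t+4$ with the following property. For every bounded set $\mathcal K\supset B_m$ and every face $\mathcal F$ of $B_n$, there is an event of probability at least $1-\delta$, determined by $\omega\setminus\mathcal K^+$ and by two independent layers in $B_{2n}$, on which $\mathcal K$ is connected to a black box $B_m(y)$ with $y\in\mathcal F$.
\end{lemma}

\begin{proof}
Choose $k$ so large that, given any $k$ lattice points, a layer blackens $B_{2t+4}(y)$ for one of them with probability at least $1-\delta/2$. Set $\gamma=\delta u^k/4$. By ergodicity, we can choose $m$ with $\bbP[B_m\nlr\infty\text{ in }\omega^-]\le\gamma^D/2$. Then choose $\ell$ so large that, given any $\ell$ lattice points, a layer blackens $B_{m+2t+4}(y)$ for one of them with probability at least $1-\gamma$.

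Let $N_n$ be the number of lattice points $y\in\partial B_n$ with $Q_y\lr B_m$ in $\omega^-\cap B_n$. Deleting the open cubes centered on $\partial B_{n+1}$ within distance $3$ of these points prevents any exit from $B_n$. These deletions are independent of $\omega^-\cap B_n$, so
$$\bbP[N_n\ge1,\ N_{n+2}=0]\ge u^{7^dD\ell}\,\bbP[1\le N_n\le D\ell].$$
The events on the left are disjoint for even $n$. We can thus choose $n$ large with $\bbP[N_n\le D\ell]\le\gamma^D$. By FKG and symmetry, the face $\mathcal F$ contributes at least $\ell$ points to $N_n$ with probability at least $1-\gamma$.

Let $T$ be the union of the cubes $Q_y$, $y\in\mathcal F$, for which the first layer blackens $B_{m+2t+4}(y)$. We have shown that
\begin{equation}\label{eq:GM}
\bbP[B_m\nlr T\text{ in }\omega^-\cap B_n]\le2\gamma.
\end{equation}
If $T$ meets $\mathcal K^+$, then one of these black boxes meets $\mathcal K$, and we are done. Otherwise, let $\mathcal Y$ be the set of lattice points $y$ such that $Q_y$ meets $\mathcal K^+$ and $Q_y\lr T$ in $(\omega\cap B_n)\setminus\mathcal K^+$. If all the open cubes centered in $\mathcal Y$ are deleted, then the event in \eqref{eq:GM} occurs, as one sees by considering the last exit of a path from $\mathcal K^+$. Therefore
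$$\bbP[T\cap\mathcal K^+=\emptyset,\ |\mathcal Y|<k]\le2\gamma u^{-k}=\delta/2.$$
If $|\mathcal Y|\ge k$, then with probability at least $1-\delta/2$ the second layer blackens $B_{2t+4}(y)$ for some $y\in\mathcal Y$. This box meets $\mathcal K$ and contains $Q_y$, so it joins $\mathcal K$ to $T$.
\end{proof}

We now grow a cluster on a coarse copy of $\bbZ^d$. To each directed edge $(v,v')$, attach two independent layers on the cubes centered in $B_{3n}(nv)$. Altogether, these layers blacken the cubes independently, each with probability at most $u$. Declare $B_{r-1}$ black. At any stage, let $\mathcal K$ be its cluster in the union of $\omega$ and the layers used so far. We stop if $\mathcal K$ reaches $\partial B_N$.

Each \emph{active} vertex $v$ comes with a lattice point $z_v\in B_n(nv)$ such that $B_m(z_v)\subset\mathcal K$. Initially, the active vertices are those with $B_m(nv)\subset B_{r-1}$, and $z_v=nv$. At each step, take an untested edge from an active vertex $v$ to an inactive vertex $v'$. Choose the face $\mathcal F$ in the direction $v'-v$ whose other coordinates have signs opposite to those of $z_v-nv$. Then $z_v+\mathcal F\subset B_n(nv')$. Add the two layers of the edge. If $\mathcal K$ now contains $B_m(y)$ for some $y\in z_v+\mathcal F$, activate $v'$ and set $z_{v'}=y$.

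Before each step, the history of the process is determined by the layers already used and by $\omega\cap\hat{\mathcal K}$. Conditionally on it, $\omega\setminus\mathcal K^+$ has its original law. By Lemma~\ref{lem:step}, each test succeeds with conditional probability at least $1-\delta$. Unless we stop, the final active set thus dominates the cluster of the initial one in Bernoulli bond percolation of parameter $1-\delta$; see \cite[Section 7.2]{Gri99}. For $\delta$ small enough depending on $d$, a Peierls argument shows that this cluster is finite with probability at most $Ce^{-cr}$. If it is infinite, then $\mathcal K$ reaches $\partial B_N$. The second property of $u$ now gives $\bbP^t_{p'}[B_r\nlr\partial B_N]\le Ce^{-cr}$.\qed

\section{Proof of Corollaries~\ref{cor:ex} and~\ref{cor:loc}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
Monotonicity and (H2) are clear. Define the color of $x$ in $\omega^t$ by applying the rule of the model to the points of $\eta^+$ at distance less than $t$ from $x$ and to the points of $\eta^-$ at distance at most $t$ from $x$. In case (c), keep only the points arriving before time $t$. The set $\omega^t$ is open and monotone, has range $t$, and satisfies (H1). It remains to check (H3).

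In case (a), $\omega$ and $\omega^t$ agree on $Q_0$ unless a ball of radius at least $t$ meets $Q_0$. This has probability at most $C\bbE[r^d;\,r\ge t]\le Ct^{-K}$.

In case (b), there is a point within Euclidean distance $t/4$ of the origin with probability at least $1-e^{-ct^d}$. When this happens and $t$ is large, a discarded point $(y,r)$ can matter on $Q_0$ only if $r\ge\|y\|/2\ge t/4$. Such a point exists with probability at most $Ct^{-K}$. For $r=0$, we get $\rho(t)\le Ce^{-ct^d}$, so the subcritical decay is exponential.

In case (c), the cube $Q_0$ is covered by time $t$ with probability at least $1-Ce^{-ct}$. Cover $Q_0$ by finitely many small boxes, and note that each of them is covered by a single ball at a positive rate. The same observation shows that the covering time $T_0$ of $Q_0$ by balls of bounded radius has an exponential tail, and $T_0$ is independent of the balls of radius at least $t$ when $t$ is large. The expected number of such balls that meet $Q_0$ before time $T_0$ is therefore at most $C\bbE[r^d;\,r\ge t]\le Ct^{-K}$. If there is none and $T_0\le t$, then $\omega$ and $\omega^t$ agree on $Q_0$.
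\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loc}]
The scales from which Lemma~\ref{lem:renorm} and Step 3 of Section~\ref{sec:main} apply depend only on $d$, on $J$, on the constants in the definition of the range and in (H3), and on a lower bound for $\bbP_p[Q_0\subset\omega]$ on $J$. They can thus be chosen uniformly for $j$ large.

If $p<p_c(\omega)$, there is $\ell_0\ge\ell_*$ with $\bbP_p[B_{\ell_0}\lr\partial B_{2\ell_0}]\le\delta/2$. For $j$ large, the same probability for $\omega_j$ is at most $\delta$, so $p\le p_c(\omega_j)$.

If $p>p_c(\omega)$, then $\bbP_p[B_t\nlr\partial B_{6t^a}]\le\Delta(t)\le t^{-b}/2$ for all large $t$. For each such $t$, the model $\omega_j$ satisfies $\mathrm{Crit}(t,p)$ when $j$ is large. By Step 3, $p_c(\omega_j)\le p+1/t$.

For the last assertion, approximate $\omega^j$ at range $t$ by $\omega^{\min(t,j)}$. The proof only uses the invariance of the law of each model and the error bound in (H3) on every cube, and both hold uniformly in $j$.
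\end{proof}

\section{Proof of Lemma~\ref{lem:renorm}}\label{sec:renorm}

Write $\ell_k=10^k\ell_0$ and $y_k=C_0\bbP_p[H_{\ell_k}]$. If $|x-y|\ge10\ell$, then $H_\ell(x)$ and $H_\ell(y)$ are independent under $\bbP^\ell_p$. By \eqref{eq:transfer},
$$y_{k+1}\le y_k^2+e_k,\qquad\text{where }e_k=C\ell_k^{d-K}\rho_*(\ell_k).$$
The sequence $(e_k)$ is nonincreasing. Choose $\ell_*$ so that $e_0\le1/16$, and take $\delta=1/(8C_0)$. By induction, $y_k\le1/8$ for all $k$. A second induction, on $j$, gives
$$y_{k+j}\le2e_k+2^{-2^j-1}.$$
Indeed, the square of the right-hand side is at most $8e_k^2+2^{-2^{j+1}-1}$, and $8e_k^2\le e_k$.

For a given index $i$, take $k=\lceil i/2\rceil$ and $j=\lfloor i/2\rfloor$. Then $\ell_k\ge\sqrt{\ell_i}$ and $2^j\ge c\,\ell_i^{1/10}$, where $c$ depends on $\ell_0$. Since $(K-d)/2\ge K/3$, we conclude that $y_i\le\Delta(\ell_i)$.\qed

\end{document}
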